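\documentclass{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\rank}{\operatorname{rank}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}

\title{Sequential Posted Pricing for Matroids\\ Beyond the Correlation Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A seller faces agents with independent private values and may serve any set of agents that is independent in a given matroid. Chawla, Hartline, Malec and Sivan showed that one take-it-or-leave-it price per agent, offered in a fixed order, gives a $2$ approximation to the optimal revenue. Yan improved the factor to $e/(e-1)\approx1.582$ using the correlation gap. For general matroids this has since been lowered only by a few millionths, with adaptive prices.

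We prove that fixed prices in a fixed order give a $7/5$ approximation for every matroid and all independent distributions. For identically distributed values we obtain the best possible factor: on every matroid it is at most the Hill--Kertz constant $1.3415$, which is already necessary for a single item. The previous bound for that case was $1.478$, again with adaptive prices. The same factors hold for social welfare, for order-selection prophet inequalities, and for the VCG mechanism with reserve prices.
\end{abstract}

\section{Introduction}

Imagine a marina that rents out berths for the season. Each boat fits only some of the berths, and its owner cares only about getting one. The harbor master knows from past seasons roughly what each owner would pay. She could collect sealed bids and run the revenue-optimal auction of Myerson~\cite{Mye81}. She would rather write a price next to each name, telephone the owners one at a time, and quote the price as long as the boat can still be accommodated. How much revenue does this convenience cost her?

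The sets of boats that can be accommodated together form a matroid. For matroid constraints, Chawla, Hartline, Malec and Sivan~\cite{CHMS10} showed that the loss is at most a factor of $2$, and Yan~\cite{Yan11} reduced this to $e/(e-1)$. Both proofs compare the pricing with a relaxation in which feasibility is required only in expectation. Against that relaxation $e/(e-1)$ is optimal, even for one item. In this paper we compare the pricing with the optimal auction itself.

\paragraph{Sequential posted pricing.}
A sequential posted-price mechanism (SPM) fixes an order on the agents and a price for each of them before any offer is made. We construct SPMs by letting each agent draw its price independently, with a distribution that depends only on its value distribution and on its interim allocation rule in the optimal auction. The agents are then approached in decreasing order of price. The revenue is an integral of expected ranks of random sets, and we bound each expected rank from below by a sum with one term per agent. What remains is a problem about a single agent.

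For identically distributed values the optimal auction itself supplies a good enough lower bound of this kind. For general distributions we derive one from a new comparison between the expected ranks of two unrelated random sets (Lemma~\ref{lem:compare}).

\paragraph{Related work.}
For a single item and identically distributed values, the optimal fraction is the solution $\Gamma\approx0.74544$ of
\begin{equation}\label{eq:kertz}
\int_0^1\frac{\Gamma\,dy}{1-\Gamma\, m(y)}=1,\qquad\text{where } m(y)=1-y+y\ln y .
\end{equation}
Hill and Kertz~\cite{HK82,Ker86} showed that no stopping rule guarantees a larger fraction of the expected maximum, and Correa et al.~\cite{CFHOV21} gave a matching threshold rule. By the equivalence between stopping rules and pricings~\cite{CFPV19}, no SPM guarantees more than a $\Gamma$ fraction of the optimal revenue. For a single item and non-identical distributions, a line of work including~\cite{BGPPS21,PT22,BC23} has reached $0.74500001$, a computer-assisted bound of Peng and Tang~\cite{PT26}.

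Much less is known for general matroids. Beyhaghi et al.~\cite{BGPPS21} improve Yan's bounds for multi-unit auctions, but obtain $1-1/e$ for arbitrary matroids. Husi\'c et al.~\cite{HKLV} refine the correlation gap in terms of rank and girth. With adaptive prices, the fraction $1/2$ is attainable in any order~\cite{KW12} and $1-1/e$ in random order~\cite{EHKS18}. The closest work is that of Esfandiari and Hajiaghayi~\cite{EH26}. They obtain $1-1/e+1.14\cdot10^{-6}$ in random order, and $0.6767$ for identical distributions in any fixed order. To our knowledge these were the best guarantees for general matroids even when the order may be chosen. Their thresholds are adaptive and their order is not chosen, whereas our prices are fixed and our order is chosen. In particular, we do not answer their question of whether $\Gamma$ is attainable in random order.

Several of our tools are borrowed. Drawing prices independently from the thresholds of the optimal auction is an idea of~\cite{BGPPS21}. The area curves and loads of Section~\ref{sec:reduction} come from the single-item arrival-time framework of~\cite{PT22,BC23,PT26}, and the change of variable in Section~\ref{sec:load} corresponds in rank one to the baseline kernel of~\cite{PT26}. We also use an inequality from reliability theory~\cite{BEM66} and the concavity of matroid rank under Poisson rounding, due to Dughmi, Roughgarden and Yan~\cite{DRY11}. Both are applied to matroid prophet inequalities, in a different way, in~\cite{EH26}.

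\paragraph{Our results.}
Table~\ref{tab:results} compares our bounds with earlier ones. Neither theorem assumes regular distributions.

\begin{theorem}\label{thm:general}
For every matroid and all independent value distributions, some SPM earns at least $5/7$ of the optimal revenue.
\end{theorem}

\begin{theorem}\label{thm:iid}
For every matroid and independent, identically distributed values, some SPM earns at least a $\Gamma$ fraction of the optimal revenue.
\end{theorem}

Theorem~\ref{thm:iid} is best possible by the single-item bound above. Theorem~\ref{thm:general} raises the guaranteed fraction from $0.632$ to $0.714$, but it does not reach $\Gamma$; see Section~\ref{sec:discussion}.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|c|c|c|c|}
\hline
Values & Earlier, fixed prices & Earlier, adaptive prices & This paper, fixed prices & Lower bound\\
\hline\hline
Independent & $\frac e{e-1}\approx1.582$ \cite{Yan11} & just below $\frac e{e-1}$ \cite{EH26} & $1.4$ (\S\ref{sec:general}) & $1/\Gamma$\\
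\hline
I.i.d. & $\frac e{e-1}$ \cite{Yan11} & $1.478$ \cite{EH26} & $1/\Gamma\approx1.3415$ (\S\ref{sec:iid}) & $1/\Gamma$\\
\hline
\end{tabular}
\caption{Approximation factors for general matroids.}
\label{tab:results}
\end{table}

\section{Problem set-up and preliminaries}

\subsection{Posted prices and threshold policies}

There are $n$ agents with independent nonnegative values $v_i$ of finite mean. The feasible sets are the independent sets of a matroid on $[n]$. Loops can never be served, so we delete them. An SPM consists of an order and a price in $[0,\infty]$ for each agent. When its turn comes, an agent is offered its price if it can feasibly join the agents served so far. It accepts if its value is at least the price.

We work with the following selection problem. Agent $i$ has a \emph{quantile} $z_i$, drawn independently and uniformly from $[0,1]$, and a \emph{weight} $x_i(z_i)$, where $x_i$ is nonnegative, nonincreasing and integrable. Put
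\[
R_i(q)=\int_0^q x_i(z)\,dz,\qquad \OPT=\E\Big[\max_{I\text{ independent}}\sum_{i\in I}x_i(z_i)\Big].
\]
A \emph{threshold policy} consists of an order and thresholds $q_i\in[0,1]$. Agent $i$ is \emph{active} if $z_i<q_i$, and the policy accepts active agents in order whenever this is feasible. The expected accepted weight is $\sum_i c_iR_i(q_i)$, where $c_i$ is the probability that the active agents before $i$ do not span $i$. We call this the \emph{value} of the policy.

\subsection{Myerson's optimal mechanism}

The ironed revenue curve $\bar R_i$ is the least concave function on $[0,1]$ that lies above the origin and all points $(\Pr[v_i\ge p],\,p\Pr[v_i\ge p])$. Each of its points is the sale probability and revenue of a finite lottery over prices. Its derivative is the ironed virtual value.

\begin{proposition}[Myerson~\cite{Mye81}]\label{prop:myerson}
With weights $x_i=\max(\bar R_i',0)$, the optimal expected revenue of a truthful, individually rational mechanism equals $\OPT$.
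\end{proposition}

The next lemma is the usual treatment of irregular distributions, as in~\cite{CHMS10}.

\begin{lemma}\label{lem:pricing}
With these weights, for every threshold policy there is an SPM whose expected revenue is at least the value of the policy.
\end{lemma}
\begin{proof}
Since $R_i(q_i)=\max_{q\le q_i}\bar R_i(q)$, some lottery over prices sells to $i$ with probability at most $q_i$ and earns $R_i(q_i)$. Use these lotteries independently, in the order of the policy. Agent $i$ receives an offer unless it is spanned by the earlier agents whose values meet their prices. So it receives one with probability at least $c_i$, independently of its own value and price. The expected revenue is at least $\sum_ic_iR_i(q_i)$, and some outcome of the lotteries does at least as well.
\end{proof}

It therefore suffices to find good threshold policies for arbitrary weight functions.

\subsection{Ranks of random sets}

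For $q\in[0,1]^n$, let $f(q)$ be the expected rank of a set that contains each $i$ independently with probability $q_i$. For $\lambda\in[0,\infty)^n$, let $S_\lambda$ be such a set with $q_i=1-e^{-\lambda_i}$, and let $\Phi(\lambda)=\E[\rank(S_\lambda)]$. We need two known facts, whose short proofs are included in Appendix~\ref{app:known}.

\begin{lemma}[\cite{DRY11}]\label{lem:concave}
The function $\Phi$ is concave, and $\partial_i\Phi(\lambda)=\Pr[i\notin\spn(S_\lambda)]$. In particular, $\partial_i\Phi$ is positive and nonincreasing in every coordinate.
\end{lemma}

\begin{lemma}[\cite{BEM66}]\label{lem:shape}
Let $h(b)$ be the probability that a random set belongs to a given downward-closed family, when each element $j$ is \emph{absent} independently with probability $b_j$. Then $h(b_1^\theta,\dots,b_n^\theta)\ge h(b)^\theta$ for $0<\theta\le1$.
\end{lemma}

Applied to the family of sets that do not span $i$, this gives
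\begin{equation}\label{eq:shape}
\partial_i\Phi(\theta\lambda)\ge(\partial_i\Phi(\lambda))^\theta\quad(\theta\le1),\qquad
\partial_i\Phi(\theta\lambda)\le(\partial_i\Phi(\lambda))^\theta\quad(\theta\ge1).
\end{equation}

\section{A reduction to single-agent problems}\label{sec:reduction}

Sort the agents by decreasing weight, breaking ties in favor of smaller quantiles, and let $I^*$ be the basis chosen by the greedy algorithm. It has maximum weight. The function $\pi_i(z)=\Pr[i\in I^*\mid z_i=z]$ is nonincreasing. For $q,y\in[0,1]$ define
\[
P_i(q)=\int_0^q\pi_i(z)\,dz,\qquad Q_i(y)=\Pr[\pi_i(z_i)>y],\qquad
A_i(y)=\int_y^1Q_i(t)\,dt=\int_0^1(\pi_i(z)-y)^+dz .
\]
We call $y$ a \emph{level} and $A_i$ the \emph{area curve} of agent $i$. The set $\{z:\pi_i(z)>y\}$ is an initial interval of length $Q_i(y)$, so
\begin{equation}\label{eq:opt}
\OPT=\sum_i\int_0^1x_i(z)\pi_i(z)\,dz=\sum_i\int_0^1R_i(Q_i(y))\,dy .
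\end{equation}
The agents of $I^*$ with $z_i<q_i$ form an independent subset of $\{i:z_i<q_i\}$. Taking expectations,
\begin{equation}\label{eq:feasible}
f(q)\ge\sum_iP_i(q_i)\qquad\text{for every }q\in[0,1]^n .
\end{equation}

Our policies let agent $i$ draw a level $y$ with some density $\tau_i\ge0$ and use the threshold $Q_i(y)$. This is possible when the \emph{load} $\int_0^1\tau_i(y)\,dy$ is at most $1$; with the remaining probability the agent gets threshold $0$. The probability that agent $i$ draws a level above $y$ and is active is
\[
Z_i(y)=\int_y^1\tau_i(t)Q_i(t)\,dt .
\]

\begin{theorem}\label{thm:reduction}
Suppose that every load is at most $1$ and that
\begin{equation}\label{eq:target}
f\big(Z_1(y_1),\dots,Z_n(y_n)\big)\ge\beta\sum_iA_i(y_i)\qquad\text{for all }y_1,\dots,y_n\in[0,1].
\end{equation}
Then some threshold policy has value at least $\beta\cdot\OPT$.
\end{theorem}
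\begin{proof}
Let $p_i(y)=R_i(Q_i(y))/Q_i(y)$, with $p_i(y)=\infty$ if $Q_i(y)=0$. This is the mean weight of agent $i$ given that it has level $y$ and is active. It is nondecreasing in $y$.

Draw the levels independently, and order the agents by decreasing $p_i$. Given the levels, the value of the policy is the expected sum of the numbers $p_i$ over accepted agents. For every $t$ the policy accepts a basis of the set of active agents with $p_i>t$. Let $y_i(t)=\inf\{y:p_i(y)>t\}$. Over the choice of levels and quantiles, that set contains each $i$ independently with probability $Z_i(y_i(t))$. The expected value of the policy is therefore
\[
\int_0^\infty f\big(Z_1(y_1(t)),\dots,Z_n(y_n(t))\big)\,dt
\ge\beta\sum_i\int_0^\infty A_i(y_i(t))\,dt
=\beta\sum_i\int_0^1R_i(Q_i(y))\,dy .
\]
By~\eqref{eq:opt} this is $\beta\cdot\OPT$. Some outcome of the levels does at least as well.
\end{proof}

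\section{An optimal approximation for identical distributions}\label{sec:iid}

Suppose that all the functions $x_i$ are equal. The greedy order is then the order of the quantiles. So $\pi_i(z)$ is the probability that $i$ is not spanned when each other agent is present independently with probability $z$. This is a polynomial, positive on $[0,1)$, with $\pi_i(0)=1$. It can differ greatly from one agent to another. However, Lemma~\ref{lem:shape} and the inequality $1-\theta z\ge(1-z)^\theta$ give, for every agent,
\begin{equation}\label{eq:iidshape}
\pi_i(\theta z)\ge\pi_i(z)^\theta\qquad(0<\theta\le1).
\end{equation}
We show that among functions with this property, exponentials are the worst case.

\begin{proof}[Proof of Theorem~\ref{thm:iid}]
Define $Z_i(y)\in[0,1)$ by
\[
P_i(Z_i(y))=\Gamma A_i(y).
\]
This is possible because $A_i(y)\le A_i(0)=P_i(1)$. The function $Z_i$ is Lipschitz and vanishes at $1$. Differentiating shows that it arises from the density $\tau_i(y)=\Gamma/\pi_i(Z_i(y))$. By~\eqref{eq:feasible}, condition~\eqref{eq:target} holds with $\beta=\Gamma$. We claim that
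\begin{equation}\label{eq:iidclaim}
\pi_i(Z_i(y))\ge1-\Gamma\,m(y).
\end{equation}
Given this, \eqref{eq:kertz} shows that every load is at most $1$, and Theorem~\ref{thm:reduction} and Lemma~\ref{lem:pricing} finish the proof.

Write $z=Z_i(y)$ and $b=\pi_i(z)$. We may assume $b<1$, so that $z>0$. Choose $c>0$ with $e^{-cz}=b$. By~\eqref{eq:iidshape}, $\pi_i(t)\ge e^{-ct}$ for $t\le z$ and $\pi_i(t)\le e^{-ct}$ for $t\ge z$. Let $D=\int_0^z(\pi_i(t)-e^{-ct})\,dt\ge0$. Then
\[
P_i(z)=D+\frac{1-b}{c},\qquad
A_i(y)\le D+\int_0^\infty(e^{-ct}-y)^+dt=D+\frac{m(y)}{c}.
\]
Since $P_i(z)=\Gamma A_i(y)$ and $\Gamma D\le D$, we get $1-b\le\Gamma\,m(y)$, which is~\eqref{eq:iidclaim}.
\end{proof}

\section{A $7/5$ approximation for matroids}\label{sec:general}

For general distributions $\pi_i$ need not satisfy~\eqref{eq:iidshape}, and we need a different lower bound on the rank in place of~\eqref{eq:feasible}. It is described by a function $a$. Informally, the part of the optimum that lies at level $u$ may be counted as if it were unblocked with probability $a(u)$.

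Fix $\beta\in(0,1)$. For $p\in[0,1]$ and $G\in(0,1]$ let
\[
k(p,G)=\int_1^\infty(p-G^\eta)^+\,\frac{d\eta}{\eta^2}.
\]
This function is convex in $p$.

\begin{definition}
A pair $(u,G)$ is \emph{admissible} if
\begin{equation}\label{eq:admissible}
\int_0^s\big[k(e^{-t},G)-\beta(e^{-t}-u)\big]\,dt\ge0\qquad\text{for all }s\ge0 .
\end{equation}
A \emph{schedule} is a continuous, piecewise linear, strictly increasing function $a:[0,1]\to(0,1]$ with $a(1)=1$, such that every pair $(u,a(u))$ is admissible. We write $w(u)=\beta/a(u)$ and $W(u)=\int_0^uw(t)\,dt$. The \emph{cost} of the schedule is
\begin{equation}\label{eq:cost}
W(1)+\int_0^1\frac{(\psi(u)^+)^2}{4u}\,du,\qquad\text{where }\psi(u)=\frac{u\,a'(u)}{a(u)}-W(u).
\end{equation}
\end{definition}

\begin{theorem}\label{thm:schedule}
If there is a schedule of cost at most $1$, then every instance has a threshold policy of value at least $\beta\cdot\OPT$.
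\end{theorem}

\begin{lemma}\label{lem:numbers}
For $\beta=5/7$ there is a schedule of cost less than $0.9985$.
\end{lemma}

Theorem~\ref{thm:general} follows from these two statements and Lemma~\ref{lem:pricing}. Lemma~\ref{lem:numbers} is an explicit calculation, given in Appendix~\ref{app:numbers}. We now prove Theorem~\ref{thm:schedule}.

\subsection{Comparing two random sets}

The next lemma says that a random set that is likely to span each element has large expected rank, when measured against any other random set.

\begin{lemma}\label{lem:compare}
Let $(u_i,G_i)$ be admissible pairs, and let $\mu\in[0,\infty)^n$ satisfy $\partial_i\Phi(\mu)\le G_i$ for all $i$. Then for every $\lambda\in[0,\infty)^n$,
\[
\Phi(\mu)\ge\beta\Big(\Phi(\lambda)-\sum_iu_i\lambda_i\Big).
\]
\end{lemma}
\begin{proof}
For $\alpha\in[0,1]$ let $h_i(\alpha)=\partial_i\Phi(\alpha\lambda)$. This function is continuous, positive and nonincreasing, with $h_i(0)=1$, and
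\begin{equation}\label{eq:ray}
\Phi(\lambda)=\sum_i\lambda_i\int_0^1h_i(\alpha)\,d\alpha .
\end{equation}

Fix $\eta\ge1$. Let $\alpha_i$ be the length of the initial interval of $[0,1]$ on which $h_i>G_i^\eta$, and let $\lambda_i'=\alpha_i\lambda_i$. The path $\alpha\mapsto(\min(\alpha,\alpha_i)\lambda_i)_i$ ends at $\lambda'$ and stays below $\alpha\lambda$. Integrating $\nabla\Phi$ along it gives $\Phi(\lambda')\ge\sum_i\lambda_i\int_0^{\alpha_i}h_i$. By~\eqref{eq:shape}, $\partial_i\Phi(\eta\mu)\le G_i^\eta$. The tangent inequality for the concave function $\Phi$ at the point $\eta\mu$ now yields
\[
\Phi(\eta\mu)-\eta\mu\cdot\nabla\Phi(\eta\mu)\ \ge\ \Phi(\lambda')-\lambda'\cdot\nabla\Phi(\eta\mu)\ \ge\ \sum_i\lambda_i\int_0^1(h_i(\alpha)-G_i^\eta)^+d\alpha .
\]
The left side divided by $\eta^2$ is the derivative of $-\Phi(\eta\mu)/\eta$, and $\Phi$ is bounded. Integrating over $\eta\ge1$ therefore gives
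\[
\Phi(\mu)\ge\sum_i\lambda_i\int_0^1k(h_i(\alpha),G_i)\,d\alpha .
\]

In view of~\eqref{eq:ray}, it remains to show for each $i$ that $\int_0^1\xi(h_i(\alpha))\,d\alpha\ge0$, where $\xi(p)=k(p,G_i)-\beta(p-u_i)$. The function $\xi$ is convex. Let $p_0=h_i(\alpha_0)$ minimize it over the range of $h_i$. If $p_0=1$ we are done, because letting $s\to0$ in~\eqref{eq:admissible} shows that $\xi(1)\ge0$.

Otherwise choose $s>0$ with $e^{-s\alpha_0}=p_0$. By~\eqref{eq:shape},
\[
h_i(\alpha)\ge e^{-s\alpha}\ge p_0\quad(\alpha\le\alpha_0),\qquad h_i(\alpha)\le e^{-s\alpha}\le p_0\quad(\alpha\ge\alpha_0).
\]
Thus $e^{-s\alpha}$ always lies between $h_i(\alpha)$ and $p_0$, and convexity gives $\xi(h_i(\alpha))\ge\xi(e^{-s\alpha})$. Finally, $\int_0^1\xi(e^{-s\alpha})\,d\alpha\ge0$ by~\eqref{eq:admissible}.
\end{proof}

\subsection{A lower bound with one term per agent}

Fix a schedule $a$. Lemma~\ref{lem:compare} charges for $\lambda_i=-\ln(1-q_i)$ rather than for $q_i$, so we need a second area curve:
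\[
B_i(u)=\int_0^1\Big(\pi_i(z)-\frac{u}{1-z}\Big)^+dz=\sup_{0\le q<1}\big[P_i(q)+u\ln(1-q)\big].
\]
For $u>0$, the set $\{z:(1-z)\pi_i(z)>u\}$ is an initial interval. Write its length as $1-e^{-L_i(u)}$. The supremum is attained at this value of $q$, and
\[
0\le L_i(u)\le-\ln u,\qquad B_i(u)=\int_u^1L_i(t)\,dt .
\]
Combining Lemma~\ref{lem:compare} with~\eqref{eq:feasible} and taking the supremum over $\lambda$, we find that
\begin{equation}\label{eq:compareB}
\partial_i\Phi(\mu)\le a(u_i)\text{ for all }i\quad\Longrightarrow\quad\Phi(\mu)\ge\beta\sum_iB_i(u_i).
\end{equation}
We next replace the hypothesis on the gradient by an explicit choice of the random set. Define
\[
H_i(u)=\int_u^1w(t)L_i(t)\,dt<\infty .
\]

\begin{lemma}\label{lem:separable}
For all $u_1,\dots,u_n\in[0,1]$, we have $\Phi(H_1(u_1),\dots,H_n(u_n))\ge\beta\sum_iB_i(u_i)$.
\end{lemma}
\begin{proof}
Let $\nu_i=H_i(u_i)$ and $G=\nabla\Phi(\nu)$. For $\theta\in[0,1]$ put
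\[
\varphi(\theta)=\max_{\mu\ge0}\ \big[\theta\,\Phi(\mu)-G\cdot\mu\big].
\]
The maximum is attained at some $\mu_\theta$, since $\Phi$ is bounded and every $G_i$ is positive. We have $\varphi(0)=0$, and $\varphi(1)=\Phi(\nu)-G\cdot\nu$ by concavity. The function $\varphi$ is convex and Lipschitz, with subgradient $\Phi(\mu_\theta)$ at $\theta$. Hence $\varphi(1)=\int_0^1\Phi(\mu_\theta)\,d\theta$.

For $\theta>0$, optimality of $\mu_\theta$ implies $\partial_i\Phi(\mu_\theta)\le\min(1,G_i/\theta)$. Apply~\eqref{eq:compareB}, using for each $i$ the least point at which $a$ is at least this number. This gives
\[
\Phi(\mu_\theta)\ge\beta\sum_i\int_0^1L_i(t)\,\mathbf 1[\theta a(t)\ge G_i]\,dt .
\]
Integrating over $\theta$,
\[
\Phi(\nu)-G\cdot\nu\ge\beta\sum_i\int_0^1L_i(t)\Big(1-\frac{G_i}{a(t)}\Big)^+dt
\ge\beta\sum_i\int_{u_i}^1L_i(t)\Big(1-\frac{G_i}{a(t)}\Big)dt .
\]
The last expression equals $\beta\sum_iB_i(u_i)-G\cdot\nu$.
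\end{proof}

\subsection{The load of an agent}\label{sec:load}

We now choose the densities so that Lemma~\ref{lem:separable} becomes condition~\eqref{eq:target}. Fix an agent and drop its index.

Let $\bar y=\lim_{z\downarrow0}\pi(z)$. Both $A$ and $B$ decrease strictly and continuously from $P(1)$ to $0$ on $[0,\bar y]$, and they vanish afterwards. Define $y(u)\in[0,\bar y]$ by $A(y(u))=B(u)$ for $u\le\bar y$, and set $y(u)=u$ for $u\ge\bar y$. This is an increasing bijection of $[0,1]$. It and its inverse are locally Lipschitz on $(0,\bar y)$, so both are absolutely continuous. Moreover $Q(y(u))\,y'(u)=L(u)$ almost everywhere.

Let $S(u)=e^{-H(u)}$, so that $S(1)=1$ and $S'=wLS$. Define the density by
\[
\tau(y(u))=w(u)S(u).
\]
Then
\begin{equation}\label{eq:Z}
Z(y(u))=\int_u^1w(t)S(t)L(t)\,dt=1-e^{-H(u)},\qquad A(y(u))=B(u).
\end{equation}

\begin{lemma}\label{lem:load}
The load of $\tau$ is at most the cost of the schedule.
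\end{lemma}
\begin{proof}
Let $\Delta(u)=y(u)-u$. We first show that
\begin{equation}\label{eq:delta}
0\le\Delta(u)\le uL(u)\qquad(0<u\le1).
\end{equation}
Only $u<\bar y$ needs an argument. The lower bound holds because $A(u)\ge B(u)$. For the upper bound, write $L=L(u)$, $q=1-e^{-L}$ and $y_1=u(1+L)$. Note that $y_1\le ue^L\le1$. By monotonicity of $\pi$ and the definition of $L$, we have $\pi\ge ue^L$ to the left of $q$ and $\pi\le ue^L$ to the right of $q$. Therefore
\[
A(y_1)\le P(q)-qy_1+(1-q)(ue^L-y_1)=P(q)+u-y_1=P(q)-uL=B(u).
\]
So $y(u)\le y_1$, which proves~\eqref{eq:delta}.

The load equals $\int_0^1wS\,(1+\Delta')\,du$. We integrate both terms by parts, using $\Delta(0)=\Delta(1)=0$ and $(wS)'=wS\,(wL-a'/a)$:
\[
\int_0^1wS\,du=W(1)-\int_0^1WwLS\,du,\qquad
\int_0^1wS\Delta'\,du=\int_0^1wS\Delta\Big(\frac{a'}a-wL\Big)du .
\]
Put $X=wL\ge0$. By~\eqref{eq:delta}, $0\le w\Delta\le uX$, so the load is at most
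\[
W(1)+\int_0^1S\Big[uX\Big(\frac{a'}a-X\Big)^+-WX\Big]du .
\]
If $X\ge a'/a$, the bracket is at most $0$. Otherwise it equals $\psi X-uX^2\le(\psi^+)^2/(4u)$. Since $0\le S\le1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:schedule}]
By~\eqref{eq:Z} and Lemma~\ref{lem:separable}, the densities satisfy~\eqref{eq:target}. By Lemma~\ref{lem:load}, their loads are at most $1$. Apply Theorem~\ref{thm:reduction}.
\end{proof}

\section{Other objectives and mechanisms}

\begin{corollary}
Let $\beta=5/7$ for independent values and $\beta=\Gamma$ for i.i.d.\ values. The following hold for every matroid.
\begin{enumerate}
\item Some fixed order and fixed thresholds, with random tie-breaking at atoms, collect in expectation at least a $\beta$ fraction of the expected maximum value of an independent set. In particular, for atomless distributions some SPM obtains a $\beta$ fraction of the optimal social welfare.
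\item There are reserve prices, one per agent, for which the VCG mechanism run on the agents who meet their reserves earns at least a $\beta$ fraction of the optimal revenue.
\end{enumerate}
\end{corollary}
\begin{proof}
Sections~\ref{sec:reduction}--\ref{sec:general} apply to arbitrary weight functions. For the first claim, let $x_i(z)$ be the value of agent $i$ at upper quantile $z$. For the second, Chawla et al.~\cite{CHMS10} prove in their appendix on VCG mechanisms that, under a matroid constraint, VCG with given reserves earns at least as much as an SPM that posts those reserves as prices.
\end{proof}

\section{Discussion}\label{sec:discussion}

For identically distributed values, no matroid is harder for sequential posted pricing than the worst single-item instance. It is natural to conjecture that the same holds for all independent distributions, so that $5/7$ could be replaced by $\Gamma$. We have not proved this. To our knowledge it is open even for one item, where the remaining gap is below $5\cdot10^{-4}$~\cite{PT26}.

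Apart from rounding, our argument loses in two places. The first is Lemma~\ref{lem:compare}, which must allow $h_i$ to follow an exponential over a bounded range only. This produces the term $gE_2(s)$ in~\eqref{eq:theta} below. If the expression there could be replaced by $1-G$, then $a(u)=1-\beta\,m(u)$ would be admissible, and $W(1)=1$ would be exactly equation~\eqref{eq:kertz}. The second is the integral in~\eqref{eq:cost}, which pays for the difference between the area curves $A_i$ and $B_i$. That difficulty is already present in rank one.

Our theorems concern the existence of good prices. The random prices are explicit in terms of the revenue curves and the interim allocation rules, but we have not analyzed the effect of estimating those rules from samples.

\begin{thebibliography}{99}

\bibitem{BGPPS21} H.~Beyhaghi, N.~Golrezaei, R.~Paes Leme, M.~P\'al and B.~Sivan. Improved revenue bounds for posted-price and second-price mechanisms. \emph{Operations Research}, 2021. arXiv:1807.03435.

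\bibitem{BEM66} Z.~W. Birnbaum, J.~D. Esary and A.~W. Marshall. A stochastic characterization of wear-out for components and systems. \emph{Annals of Mathematical Statistics}, 1966.

\bibitem{BC23} A.~Bubna and A.~Chiplunkar. Prophet inequality: Order selection beats random order. In \emph{EC}, 2023.

\bibitem{CHMS10} S.~Chawla, J.~D. Hartline, D.~Malec and B.~Sivan. Multi-parameter mechanism design and sequential posted pricing. In \emph{STOC}, 2010. arXiv:0907.2435.

\bibitem{CFHOV21} J.~Correa, P.~Foncea, R.~Hoeksma, T.~Oosterwijk and T.~Vredeveld. Posted price mechanisms and optimal threshold strategies for random arrivals. \emph{Mathematics of Operations Research}, 2021.

\bibitem{CFPV19} J.~Correa, P.~Foncea, D.~Pizarro and V.~Verdugo. From pricing to prophets, and back! \emph{Operations Research Letters}, 2019.

\bibitem{DRY11} S.~Dughmi, T.~Roughgarden and Q.~Yan. From convex optimization to randomized mechanisms: Toward optimal combinatorial auctions. In \emph{STOC}, 2011. arXiv:1103.0040.

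\bibitem{EHKS18} S.~Ehsani, M.~Hajiaghayi, T.~Kesselheim and S.~Singla. Prophet secretary for combinatorial auctions and matroids. In \emph{SODA}, 2018.

\bibitem{EH26} H.~Esfandiari and M.~Hajiaghayi. Prophet secretary for matroids and XOS valuations: A separation at $1-1/e$ and a $0.6767$ guarantee for i.i.d.\ weights. arXiv:2611.06891, 2026.

\bibitem{HK82} T.~P. Hill and R.~P. Kertz. Comparisons of stop rule and supremum expectations of i.i.d.\ random variables. \emph{Annals of Probability}, 1982.

\bibitem{HKLV} E.~Husi\'c, Z.~K. Koh, G.~Loho and L.~A. V\'egh. On the correlation gap of matroids. arXiv:2209.09896, 2022.

\bibitem{Ker86} R.~P. Kertz. Stop rule and supremum expectations of i.i.d.\ random variables: A complete comparison by conjugate duality. \emph{Journal of Multivariate Analysis}, 1986.

\bibitem{KW12} R.~Kleinberg and S.~M. Weinberg. Matroid prophet inequalities. In \emph{STOC}, 2012.

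\bibitem{Mye81} R.~Myerson. Optimal auction design. \emph{Mathematics of Operations Research}, 1981.

\bibitem{PT22} B.~Peng and Z.~G. Tang. Order selection prophet inequality: From threshold optimization to arrival time design. In \emph{FOCS}, 2022.

\bibitem{PT26} B.~Peng and Z.~G. Tang. Order-selection prophet inequality (almost) goes i.i.d. arXiv:2610.34892, 2026.

\bibitem{Yan11} Q.~Yan. Mechanism design via correlation gap. In \emph{SODA}, 2011.

\end{thebibliography}

\appendix

\section{Two facts about random sets}\label{app:known}

\begin{proof}[Proof of Lemma~\ref{lem:concave}]
For any set function $\rho$, we have $\partial_i\E[\rho(S_\lambda)]=\E[\rho(S_\lambda\cup\{i\})-\rho(S_\lambda)]$. Applying this twice gives
\[
\partial_i\Phi=\Pr[i\notin\spn(S_\lambda)],\qquad
-\partial_j\partial_i\Phi=\Pr\big[i\in\spn(S_\lambda\cup\{j\})\setminus\spn(S_\lambda)\big].
\]
For a fixed set $T$, the relation $i\in\spn(T\cup\{j\})\setminus\spn(T)$ is an equivalence relation on the elements outside $\spn(T)$, by the exchange property. Its indicator matrix is thus block diagonal, with blocks that are all ones or zero, and so it is positive semidefinite. The Hessian of $\Phi$ is minus an average of such matrices. Finally, $\partial_i\Phi>0$ because $S_\lambda$ is empty with positive probability and there are no loops.
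\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shape}]
We use induction on $n$, the case $n=0$ being trivial. Let $h_0\ge h_1$ be the probabilities of the event under $b$ when element $n$ is forced to be absent and present, respectively. By induction,
\[
h(b_1^\theta,\dots,b_n^\theta)\ge b_n^\theta h_0^\theta+(1-b_n^\theta)h_1^\theta=h_1^\theta+\big[(b_nh_0)^\theta-(b_nh_1)^\theta\big].
\]
The bracket is the increment of the concave function $t^\theta$ over an interval of length $b_n(h_0-h_1)$ that starts at $b_nh_1\le h_1$. It is at least the increment over the interval of the same length that starts at $h_1$, which is $h(b)^\theta-h_1^\theta$.
\end{proof}

\section{Proof of Lemma~\ref{lem:numbers}: a schedule for $\beta=5/7$}\label{app:numbers}

\subsection{Admissible pairs}

Let $E_j(s)=\int_1^\infty e^{-s\eta}\eta^{-j}d\eta$ denote the exponential integrals. They satisfy $E_2'=-E_1$ and $E_2(s)+sE_1(s)=e^{-s}$. Write $g=-\ln G$. Direct integration shows that $k(e^{-t},G)$ equals $e^{-t}-E_2(g)$ for $t\le g$, and $gE_1(t)$ for $t\ge g$. Hence
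\begin{equation}\label{eq:theta}
\Theta(s,G):=\int_0^sk(e^{-t},G)\,dt=
\begin{cases}
1-e^{-s}-sE_2(g),& s\le g,\\
1-G-gE_2(s),& s\ge g.
\end{cases}
\end{equation}

\begin{lemma}\label{lem:test}
The admissible pairs form a convex set that contains $(0,1-\beta)$ and $(1,1)$. A pair $(u,G)$ is admissible if, for some $s>0$,
\begin{equation}\label{eq:test}
g\le\beta s,\qquad u\ge e^{-s}-\frac{gE_1(s)}{\beta},\qquad 1-G-ge^{-s}\ge\beta\,m(e^{-s}).
\end{equation}
\end{lemma}
\begin{proof}
Condition~\eqref{eq:admissible} reads $\Theta(s,G)+\beta us\ge\beta(1-e^{-s})$. Both expressions in~\eqref{eq:theta} are concave in $G$; for the first, note that $E_2(g)=\int_1^\infty G^\eta\eta^{-2}d\eta$. Their derivatives in $g$ are $sE_1(g)$ and $e^{-g}-E_2(s)$, which agree at $g=s$. So $\Theta(s,\cdot)$ is concave, and the admissible set is convex. The pair $(1,1)$ is admissible because $s\ge1-e^{-s}$.

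Let $\xi(p)=k(p,G)-\beta(p-u)$, a convex function. For the pair $(0,1-\beta)$ we have $\xi(0)=0$. So, as $t$ increases, $\xi(e^{-t})$ can change sign only from positive to negative. Its integral over $[0,\infty)$ is $1-G-\beta=0$, and hence all its partial integrals are nonnegative.

Now assume~\eqref{eq:test}. Increasing $u$ preserves~\eqref{eq:admissible}, so we may assume that the second condition is an equality. Then $\xi(e^{-s})=0$ and $\xi'(e^{-s})=g/s-\beta\le0$. By convexity, $\xi(e^{-t})\ge0$ for $t\ge s$, while on $[0,s]$ it can change sign only from positive to negative. The smallest partial integral is therefore attained at $0$ or at $s$. At $s$ it equals
\[
1-G-gE_2(s)-\beta(1-e^{-s})+\beta us=1-G-ge^{-s}-\beta\,m(e^{-s})\ge0 .\qedhere
\]
\end{proof}

\subsection{The schedule and its cost}

Let $\beta=5/7$, and let $a$ interpolate linearly between the points $(u,G)$ in the table below. The entries for $u$, $G$ and $s$ are exact, and those in the next four columns are rounded. Every interior row satisfies~\eqref{eq:test}, so $a$ is a schedule by Lemma~\ref{lem:test}.

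\begin{center}\small
\begin{tabular}{|c|c||c|c|c|c||c|c|}
\hline
$u$ & $G=a(u)$ & $s$ & $E_1(s)$ & $1-G-ge^{-s}$ & $\beta\,m(e^{-s})$ & $W(u)$ & bound on $\psi$\\
\hline\hline
0 & $2/7$ & & & & & 0 & \\
0.0125 & 0.330 & 4 & 0.003779 & 0.64969 & 0.64887 & 0.02905 & $10u$\\
0.0321 & 0.379 & 3 & 0.013048 & 0.57270 & 0.57204 & 0.06861 & 0.15\\
0.0518 & 0.419 & 2.5 & 0.024915 & 0.50960 & 0.50907 & 0.10390 & 0.15\\
0.0843 & 0.474 & 2 & 0.048901 & 0.42497 & 0.42428 & 0.15596 & 0.15\\
0.1397 & 0.551 & 1.5 & 0.100020 & 0.31601 & 0.31584 & 0.23332 & 0.125\\
0.2384 & 0.656 & 1 & 0.219384 & 0.18890 & 0.18874 & 0.35043 & 0.05\\
0.3370 & 0.737 & 0.7 & 0.373769 & 0.11146 & 0.11129 & 0.4517 & 0\\
0.4317 & 0.800 & 0.5 & 0.559774 & 0.06466 & 0.06443 & 0.5397 & 0\\
0.5672 & 0.872 & 0.3 & 0.905677 & 0.02653 & 0.02638 & 0.6556 & 0\\
0.7847 & 0.954 & 0.1 & 1.822924 & 0.00339 & 0.00334 & 0.8259 & 0\\
1 & 1 & & & & & 0.9833 & 0\\
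\hline
\end{tabular}
\end{center}

Consider a piece $[u_0,u_1]$ on which $a$ has slope $b$. Then
\[
W(u_1)-W(u_0)=\frac{\beta}{b}\ln\frac{a(u_1)}{a(u_0)},
\]
which gives the column $W(u)$. In particular $W(1)<0.9834$. On the same piece, $W(u)\ge W(u_0)+\beta(u-u_0)/a(u)$, so
\[
\psi(u)\le\frac{bu-\beta(u-u_0)}{a(u)}-W(u_0).
\]
On the first piece the right side is at most $(b-\beta)u/a(0)=9.9\,u$. On every other piece it is a ratio of linear functions, so it is largest at an endpoint. Evaluating it at the endpoints gives the last column, whose entry in each row refers to the piece that ends in that row. Therefore
\[
\int_0^1\frac{(\psi^+)^2}{4u}\,du\le\frac{100\,(0.0125)^2}{8}+\frac{0.15^2}{4}\ln\frac{843}{125}+\frac{0.125^2}{4}\ln\frac{1397}{843}+\frac{0.05^2}{4}\ln\frac{2384}{1397}<0.0151 .
\]
The cost is less than $0.9834+0.0151=0.9985$. \qed

\end{document}
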